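\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\q}{{\mathfrak q}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fe}{{\mathfrak e}}
\newcommand{\fk}{{\mathfrak k}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fr}{{\mathfrak r}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\fv}{{\mathfrak v}}
\newcommand{\bg}{\widehat{\g}}
\newcommand{\bh}{\widehat{\h}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\BGG}{{\mathcal O}}
\newcommand{\cat}{{\mathcal C}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\D}{{\mathbf D}}
\newcommand{\DW}{{\mathbf D}^{\W}}
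\newcommand{\1}{{\mathbf 1}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\od}{\mathrm{od}}
\newcommand{\neu}{\mathrm{ne}}
\newcommand{\lam}{\lambda}
\newcommand{\che}{^{\vee}}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Aut}{Aut}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[subsection]
\newtheorem*{MainTh}{Main Theorem}
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}[Th]{Remark}

\title[Quantum reduction for arbitrary nilpotent elements]
{Quantum reduction for arbitrary nilpotent elements
and the Kac-Roan-Wakimoto conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the quantum reduction attached to a basic classical Lie
superalgebra $\g$ and an arbitrary even nilpotent element, at an arbitrary
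level. We prove that it is exact on the Kazhdan-Lusztig category and that it
sends the simple affine vertex algebra to zero or to the simple
$\W$-algebra, as conjectured by Kac, Roan and Wakimoto and by Kac and
Wakimoto. For $\g=\mathfrak{sl}(m|n)$, $m\ne n$, it sends every irreducible
object of that category to zero or to an irreducible module. We show by
examples that the last statement fails for $\mathfrak{sp}_4$, and that the
irreducibility conjecture for general admissible weights fails for $G_2$.
\end{abstract}
\maketitle

\section{Introduction}
Fix a simple finite-dimensional Lie superalgebra $\g$ carrying a
non-degenerate even supersymmetric invariant form, an even nilpotent element
$f$ together with a good grading, and a level $k\in\C$ of the affinization
$\bg$. Simple Lie algebras are included. The quantum reduction of Feigin and
Frenkel \cite{FF} and of Kac, Roan and Wakimoto \cite{KRW} attaches to these
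data a vertex algebra $\W^k(\g,f)$ and functors $M\mapsto H^i(M)$ from
$\bg$-modules of level $k$ to $\W^k(\g,f)$-modules.

Let $L(\lam)$ be the irreducible $\bg$-module of highest weight $\lam$.
Conjecture 3.1B of \cite{KRW} predicts that the reduction of $L(\lam)$ is
zero or irreducible when $\lam$ is admissible. The form of the conjecture
most used in applications concerns the simple affine vertex algebra
$L_k(\g)=L(k\Lambda_0)$ at any level. It asserts that $H^0(L_k(\g))$ is zero
or is the simple quotient of $\W^k(\g,f)$ \cite{KRW,KW2}.

For the minimal nilpotent element $f=f_\theta$, Arakawa \cite{A1} proved that
$H^i$ vanishes on the category $\BGG_k$ for $i\neq0$, and that $H^0(L(\lam))$
is zero or irreducible for all $\lam$. Later progress concerns mainly Lie
algebras. For these, vanishing on the Kazhdan-Lusztig category $\KL_k$ is
known for all $f$ \cite{FG,A5}. Irreducibility theorems for the
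``$-$''-reduction were obtained for principal $f$ in \cite{A2} and in type
$A$ in \cite{A3}. The principal ``$+$''-reduction of admissible modules was
determined by Dhillon \cite{Dh}. The simplicity of $H^0(L_k(\g))$ has been
verified in many cases, in particular at the critical level and at admissible
levels under conditions on $f$ \cite{A1,A2,A3,A4,AvE}. To our knowledge it
has remained open in general, even for Lie algebras; it is a hypothesis in
\cite{SYZ}, for instance.

\begin{MainTh}
Let $f$, its good grading and the level $k\in\C$ be arbitrary.
\begin{enumerate}
\item {\rm(Theorem \ref{Th:vanishing})}
$H^i(M)=0$ for all $i\ne0$ and all $M\in\KL_k$.
\item {\rm(Theorem \ref{Th:simple})}
$H^0(L_k(\g))$ is zero or is the simple graded quotient of $\W^k(\g,f)$.
\item {\rm(Theorem \ref{Th:typeA})}
If $\g=\mathfrak{sl}(m|n)$ with $m>n\geq0$, then $H^0(L)$ is zero or
irreducible for every irreducible $L\in\KL_k$.
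\item {\rm(Theorem \ref{Th:O})}
Suppose that the even part of $\g$ has no component of degree $>1$, and that
the Borel subalgebra satisfies the genericity condition \eqref{eq:short}.
Then $H^i$ vanishes on all of $\BGG_k$ for $i\ne0$, and every $H^0(L(\lam))$
is a finite direct sum of irreducible modules. It is zero or irreducible if
the group $R_\chi$ of Subsection \ref{ss:O} is connected.
\end{enumerate}
\end{MainTh}

For $f=f_\theta$ all the hypotheses in (4) hold, and we recover the vanishing
and irreducibility theorems of \cite{A1}. Part (1) is new only for
superalgebras. Part (2) is our principal result. For a Lie algebra $\g$,
together with \cite{A5}, it shows that the associated variety of the simple
$\W$-algebra is the intersection of the associated variety of $L_k(\g)$ with
the Slodowy slice, whenever this intersection is non-empty.

The theorem of \cite{A1} does not extend verbatim to all $f$. For a Lie
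algebra with a component of degree $>1$, the functor $H^0$ is not exact on
$\BGG_k$ (Remark \ref{Rem:sharp}). Part (3) is false for $\mathfrak{sp}_4$,
and the conjecture for general admissible weights is false for $G_2$
(Appendix). We do not know whether $H^0(L)$ is completely reducible for every
$\g$, every $f$ and every irreducible $L\in\KL_k$.

\medskip

The paper is arranged as follows. Sections 2 and 3 fix notation and recall
the BRST complex. In Section 4 we turn a $\bg$-module into a Whittaker module
by finitely many Ore localizations, of the kind used in \cite{Ma}. In Section
5 we show that this operation preserves the BRST cohomology, and that
singular vectors for the $\W$-algebra correspond to Whittaker vectors. The
idea of studying the reduction through Whittaker modules for compact open
subalgebras comes from the principal case \cite{FG,R,DR}. Section 6 contains
parts (1) and (2) of the Main Theorem. Section 7 contains parts (3) and (4);
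there we adapt the deformation of gradings of Gomez, Gourevitch and Sahi
\cite{GGS}. The key computation, on which Section 6 rests, is made in Section
8. As in \cite{A1}, it concerns the dual of an induced module.

\section{Preliminaries}
\subsection{}
Let $(\,|\,)$ be the form on $\g$. The superscripts $\ev$ and $\od$ denote
even and odd parts. Brackets, symmetric and exterior powers, and submodules
are understood in the super sense. Let $x\in\g^{\ev}$ define a good grading
$\g=\bigoplus_{j\in\frac12\Z}\g_j$ for $f$. This means that $\ad x=j$ on
$\g_j$, that $f\in\g_{-1}$, and that $\ad f:\g_j\to\g_{j-1}$ is injective for
$j\ge\frac12$ and surjective for $j\le\frac12$. Thus the centralizer $\g^f$
lies in $\g_{\le0}$, and
\begin{equation}\label{eq:dim}
\dim\g^f=\dim\g_0+\dim\g_{1/2}.
\end{equation}
Put $\n=\g_{>0}$. Fix a Cartan subalgebra $\h\ni x$ of $\g^{\ev}$ and a basis
of $\g$ made of $\h$-eigenvectors of pure parity.

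\subsection{}
For a subspace $\fs\subset\g$ put $L\fs=\fs[t,t\inv]$, $L_+\fs=\fs[t]$ and
$L_-\fs=t\inv\fs[t\inv]$. We write $u(n)=u\otimes t^n$. Let
$\bg=L\g\oplus\C K\oplus\C\D$ be the Kac-Moody affinization, and
$\bh=\h\oplus\C K\oplus\C\D$. All $\bg$-modules are assumed to be of level
$k$ and smooth, that is, each vector is killed by $t^N\g[t]$ for some $N$.

Let $\cat_k$ be the category of $\bg$-modules on which $\D$ and $x$ are
semisimple, $\n$ is locally nilpotent, and the eigenvalues of $\D$ lie in
finitely many sets $s-\Z_{\ge0}$. It contains the category $\BGG_k$ of
\cite{A1}, defined by a Borel subalgebra $\fb\supset\h\oplus\n$ of $\g$. Let
$\KL_k\subset\cat_k$ consist of the modules on which $\h$ is semisimple and
$\D$ has finite-dimensional eigenspaces.

The Chevalley anti-automorphism of $\bg$, which is the identity on $\bh$,
makes the graded dual $M^*$ of $M\in\KL_k$ an object of $\KL_k$ with the same
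character. This is an anti-equivalence, and $L_k(\g)^*\cong L_k(\g)$.

\subsection{}
Put $\fp=L_+\g\oplus\C K\oplus\C\D$. For a finite-dimensional
$\bh$-semisimple $\fp$-module $E$ of level $k$ killed by $t\g[t]$, let
$V(E)=U(\bg)\otimes_{U(\fp)}E$. The universal affine vertex algebra is
$V^k(\g)=V(\C)$. Every $M\in\cat_k$ has the Koszul resolution
$P_\bullet\to M$ in $\cat_k$, with
\begin{equation}\label{eq:Koszul}
P_p=U(\bg)\otimes_{U(\fp)}\bigl(\Lambda^p(\bg/\fp)\otimes M\bigr).
\end{equation}
If $M\in\KL_k$, then each $P_p$ is an increasing union of modules having
finite filtrations with quotients of the form $V(E)$.

\subsection{}
Define $\chi:L\g\to\C$ by $\chi(u(n))=-(f|u)\delta_{n,-1}$. The sign is
opposite to that of \cite{A1}. For $z,w\in L\g$ put
\[
\tilde z=z-\chi(z),\qquad \omega(z,w)=\chi([z,w]),
\]
the bracket being taken in $L\g$. The radical of $\omega$ is $L\g^f$, and
$\omega$ vanishes on $L_+\g$ and on $L_-\g$. For $z=u(m)$ and $w=v(n)$ we
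have, on any $\bg$-module,
\begin{equation}\label{eq:comm}
[\tilde z,\tilde w]=\widetilde{[z,w]}+\omega(z,w)+km\delta_{m+n,0}(u|v).
\end{equation}
If $\chi$ restricts to a character of a subalgebra $\q$, then {\em
invariants, homology and cohomology of $\q$ are always taken for the twisted
action $z\mapsto\tilde z$}.

\subsection{}
Put $\DW=\D+x$. In Sections 2--6 and 8, a {\em weight} is an eigenvalue of
$\DW$. Thus $u(n)$, $u\in\g_j$, has weight $j+n$. Decompose
$\bg=\bg_{<0}\oplus\bg_0\oplus\bg_{>0}$ according to weight, and set
\begin{gather*}
\fv=\bg_0\cap L\n,\qquad \fu=\fv^{\ev},\qquad \fa=\bg_{>0}\cap L_-\g,\\
\m=\bg_{>0}\oplus\fv,\qquad \m'=\bg_{>0}\oplus\fu,\qquad
\fk=\fa^{\ev}\oplus\fu,\\
a=\dim\fa^{\ev},\qquad b=\dim\fk=a+\dim\fu.
\end{gather*}
The spaces $\fv$ and $\fa$ are finite-dimensional and lie in
$L_-\g_{\ge1}$. The even part of $\m\cap L_-\g$, and of $\m'\cap L_-\g$, is
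$\fk$.

\subsection{}
A {\em grading element} is an element $\eta=c\D+h$, where $c>0$ and
$h\in\h$ has real eigenvalues on $\g$. We write $\eta(z)$ for the eigenvalue
of $\ad\eta$ on an eigenvector $z$. Put $\eta_0=x+c\DW$ with $c$ a large even
integer. Then, for every basis vector $z$ of $L\g$,
\begin{equation}\label{eq:eta0}
\eta_0(z)\ge1\ \text{ if }z\in\m,\qquad \eta_0(z)\le0\ \text{ otherwise}.
\end{equation}

\section{The Kac-Roan-Wakimoto construction}
\subsection{}
Let $\F^{\neu}$ be the Fock module of the neutral free superfermions
$\Phi_z$, $z\in L\g_{1/2}$. They satisfy $[\Phi_z,\Phi_w]=-\omega(z,w)$, and
$\Phi_z$ kills the vacuum $\1$ if $z\in L_+\g_{1/2}$. We put $\Phi_z=0$ for
$z\in L\g_{\ge1}$.

Let $B$ be our basis of $L\n$. The charged free superfermions
$\psi_z,\psi^z$, $z\in B$, have parity opposite to that of $z$, and their
only non-zero brackets are $[\psi_z,\psi^z]=1$. Put $S_0=B\cap L_+\n$. Let
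$S\subset B$ be the union of $S_0$ and a finite set. We denote by $\F_S$ the
Fock module whose vacuum $\1$ is killed by $\psi_z$ for $z\in S$ and by
$\psi^z$ for $z\notin S$. It has a cohomological grading in which $\1$,
$\psi^z$, $\psi_z$ have degrees $0$, $1$, $-1$.

For a $\bg$-module $M$, the space $C(M,\F_S)=M\otimes\F^{\neu}\otimes\F_S$ is
a complex with the differential
\[
d=\sum_{z\in B}(-1)^{p(z)}(\tilde z+\Phi_z)\psi^z
-\frac12\sum_{z,w,y\in B}(-1)^{p(z)p(y)}c_{zw}^y\psi^z\psi^w\psi_y .
\]
Here $p$ is the parity and the $c_{zw}^y$ are the structure constants. By
definition \cite{KRW},
\[
H^i(M)=H^i(C(M,\F_{S_0})),\qquad \W^k(\g,f)=H^0(V^k(\g)).
\]
For any smooth graded module $\F$ over the charged superfermions, $C(M,\F)$
is a differential graded module over the vertex algebra
$C(V^k(\g),\F_{S_0})$. Hence its cohomology is a $\W^k(\g,f)$-module. We
shall also use
\[
\F^\sharp=\F_{B\cap\m},\qquad H_\sharp^i(M)=H^i(C(M,\F^\sharp)).
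\]
The differential preserves weights. On $\W^k(\g,f)$ the weight is minus the
conformal weight.

\subsection{}
For $u\in\g_{\le0}$, let $J^{(u)}(n)$ be the sum of $u(n)$ and the usual
normally ordered combination of the terms $\psi_y\psi^z$ with $y$ occurring
in $[u(n),z]$ (see \cite{KW1}, or \cite[Section 5]{A1}).

\begin{Th}[{Kac and Wakimoto \cite[Theorem 4.1]{KW1}}]\label{Th:KW}
For $u\in\g^f\cap\g_{-j}$ there is a closed field $W^{(u)}$ of conformal
weight $1+j$ such that $W^{(u)}-J^{(u)}$ is a linear combination of normally
ordered products of the fields $J^{(v)}$, $v\in\g_{-s}$, $0\le s<j$, the
neutral fields, and their derivatives. The $W^{(u)}$ strongly generate
$\W^k(\g,f)$.
\end{Th}

In particular the weight zero subspace of $\W^k(\g,f)$ is spanned by the
vacuum. Write $W^{(u)}(\zeta)=\sum_n W^{(u)}(n)\zeta^{-n-1}$. A vector of a
$\W^k(\g,f)$-module is called {\em singular} if it is killed by all the
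$W^{(u)}(n)$ with $u(n)\in\m$, that is, with $n>j$.

\section{Localization}
\subsection{}
Let $z\in L_-\g^{\ev}$ be $\ad$-nilpotent. The powers of $\tilde z$ form an
Ore set in $U(\bg)$, and for $y\in U(\bg)$ we have the finite sums
\begin{equation}\label{eq:Ore}
\begin{aligned}
y\tilde z^{-n}&=\sum_{i\ge0}\binom{n+i-1}{i}\tilde z^{-n-i}(\ad z)^i(y),\\
\tilde z^{-n}y&=\sum_{i\ge0}\binom{-n}{i}(\ad z)^i(y)\tilde z^{-n-i}.
\end{aligned}
\end{equation}
The first formula shows that the exact functor $N\mapsto N[\tilde z\inv]$
preserves smoothness. Let $\Gamma_z(N)$ be the complex
$N\to N[\tilde z\inv]$ placed in degrees $0$ and $1$, and let $T_zN$ be its
cokernel. For a complex $N$ we take the total complex. There is a natural
surjection $\Gamma_z(N)\to N$.

\begin{Lem}\label{Lem:gen}
Let $z_1,\dots,z_s$ be commuting elements as above, and let $N$ be
irreducible. Suppose that a submodule $X\subset T_{z_s}\cdots T_{z_1}N$
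contains the classes of all the vectors
$\tilde z_s^{-n_s}\cdots\tilde z_1^{-n_1}v$, for some non-zero $v\in N$. Then
$X$ is the whole module.
\end{Lem}
\begin{proof}
By the second formula of \eqref{eq:Ore}, the vectors $v$ with this property
form a submodule of $N$.
\end{proof}

\subsection{}
Call a subalgebra $\q\subset L\g$ {\em positive} if $\q=\q_+\oplus\q_-$ with
$\q_\pm\subset L_\pm\g$, if $\chi([\q,\q])=0$, and if some grading element
$\eta$ preserves $\q$ and has positive eigenvalues on it. Then $\q$ is also a
subalgebra of $\bg$, and $\q_-$ is finite-dimensional and consists of
$\ad$-nilpotent elements. By \eqref{eq:eta0}, $\m$ and $\m'$ are positive.

A $\bg$-module $N$ is {\em $\q$-Whittaker} if each vector is killed by a
power of the kernel $I_\q$ of $\chi:U(\q)\to\C$. By smoothness, $\q$ acts on
each $U(\q)v$ through a finite-dimensional nilpotent quotient. So, by Engel's
theorem, the condition means that each $U(\q)v$ is finite-dimensional and
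that the homogeneous operators $\tilde z$, $z\in\q$, are nilpotent on it. It
follows that Whittaker modules are closed under subquotients and extensions,
and that $N^\q\ne0$ if $N\neq0$. By the PBW theorem, a $\q^{\ev}$-Whittaker
module is $\q$-Whittaker. For any $N$, we define $H^\bullet(\q,N)$ by the
complex $N\otimes\Lambda^\bullet(\q^*)$, where $\q^*$ is the graded dual.

Put $\fc=\q_-^{\ev}$. Choose a basis $z_1,\dots,z_s$ of $\fc$ such that the
span of $z_1,\dots,z_{i-1}$ is an ideal in the span of $z_1,\dots,z_i$, for
each $i$. Put
\[
\Gamma_\fc=\Gamma_{z_s}\cdots\Gamma_{z_1},\qquad
\Gamma^i_\fc(M)=H^i(\Gamma_\fc(M)),\qquad
T_\fc=\Gamma_\fc^s=T_{z_s}\cdots T_{z_1}.
\]

\begin{Lem}\label{Lem:loc}
Let $\q$ be positive and let $M$ be $\q_+$-Whittaker.
\begin{enumerate}
\item The map $\Gamma_\fc(M)\to M$ induces an isomorphism on
$H^\bullet(\q,-)$.
\item The modules $\Gamma_\fc^i(M)$ are $\q$-Whittaker. Up to isomorphism
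they do not depend on the basis.
\item If $H^i(\q,M)=0$ for $i<p$, then $\Gamma^i_\fc(M)=0$ for $i<p$, and
$\Gamma^p_\fc(M)^\q=H^p(\q,M)$.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) Suppose that $\tilde z$, $z\in\fc$, is bijective on $N$. The action of
$z$ on $N\otimes\Lambda^\bullet(\q^*)$ is null-homotopic. It is also
bijective, being the sum of $\tilde z$ and a commuting locally nilpotent
operator. Hence $H^\bullet(\q,N)=0$. Apply this to the terms of the kernel of
each map $\Gamma_{z_i}(-)\to(-)$.

(2) Let $\q'$ be an ideal in a subalgebra $\q'\oplus\C z$ of $\q^{\ev}$,
with $z\in\fc$, and let $N$ be $\q'$-Whittaker. Since $\ad z$ preserves the
powers of $I_{\q'}$, formula \eqref{eq:Ore} shows that $N[\tilde z\inv]$ is
$\q'$-Whittaker. Hence the kernel and cokernel of $N\to N[\tilde z\inv]$ are
$(\q'\oplus\C z)$-Whittaker. By induction, $\Gamma_\fc$ of any bounded
complex has $\fc$-Whittaker cohomology.

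Let $\Gamma$ and $\Gamma'$ come from two bases. By (1), the maps from
$\Gamma'\Gamma(M)$ to $\Gamma(M)$ and to $\Gamma'(M)$ induce isomorphisms on
$H^\bullet(\fc,-)$. Their cones are acyclic, because a lowest non-zero
cohomology module would have non-zero $\fc$-invariants. This proves the
independence.

Now take a basis of $\eta$-eigenvectors with
$\eta(z_1)\ge\dots\ge\eta(z_s)$. Each space
$\q_+^{\ev}\oplus\C z_1\oplus\dots\oplus\C z_i$ is an ideal in the next one.
So the induction above shows that $\Gamma^i_\fc(M)$ is
$\q^{\ev}$-Whittaker.

(3) If $\Gamma^r_\fc(M)$ is the lowest non-zero cohomology module, then
$H^r(\q,M)=\Gamma_\fc^r(M)^\q\ne0$ by (1) and (2), and $H^i(\q,M)=0$ for
$i<r$.
\end{proof}

\section{The BRST cohomology of Whittaker modules}
\subsection{}
Let $\mathcal X_k$ be the category of $\m$-Whittaker $\bg$-modules on which
$\DW$ is semisimple. The following is an affine version of Skryabin's theorem
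\cite{Sk}; compare \cite{R,DR} for the principal case.

\begin{Pro}\label{Pro:Sk}
Let $X\in\mathcal X_k$.
\begin{enumerate}
\item $H_\sharp^i(X)=0$ for $i\ne0$.
\item The map $v\mapsto v\otimes\1\otimes\1$ identifies $X^\m$ with the space
of singular vectors of $H^0_\sharp(X)$. Every non-zero submodule of
$H^0_\sharp(X)$ contains a non-zero singular vector.
\item $H^0_\sharp$ is exact and faithful on $\mathcal X_k$, and
$H^0_\sharp(X)$ is irreducible if and only if $X$ is.
\end{enumerate}
\end{Pro}
\begin{proof}
{\em Step 1: filtrations.}
For a basis vector $z$ of $L\g$ put $\deg z=\frac12-\eta_0(z)\in\frac12\Z$.
By \eqref{eq:eta0}, $\deg z<0$ if $z\in\m$, and $\deg z>0$ otherwise. Let
$U_p$ be the span of the monomials $\tilde z_1\cdots\tilde z_r$ of total
degree $\le p$. On the right of \eqref{eq:comm}, the first term has degree
$\deg z+\deg w-\frac12$. The second is non-zero only if $\deg z+\deg w=0$,
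and the third only if $\deg z+\deg w=1$. Hence $U_p$ is spanned by the
ordered monomials of degree $\le p$ in which the factors from $\m$ stand on
the right.

Call an exhaustive increasing filtration of $X$, indexed by $\frac12\Z$, {\em
compatible} if $F_pX=0$ for $p<0$ and $U_qF_pX\subset F_{p+q}X$. The symbols
$\bar z$ of the operators $\tilde z$ then satisfy
$[\bar z,\bar w]=\omega(z,w)$ on $\gr X$. One compatible filtration is
\begin{equation}\label{eq:can}
F_pX=\{v\in X\mid U_qv=0\text{ for all }q<-p\}.
\end{equation}
It is exhaustive because $X$ is smooth and $\m$-Whittaker. An ordered
monomial of negative degree ends with a factor from $\m$. Therefore, for
\eqref{eq:can}, we have $F_0X=X^\m$, and the joint kernel in $\gr X$ of the
$\bar z$, $z\in\m$, is $\gr_0X$.

{\em Step 2: the graded complex.}
Take any compatible filtration. Give $\Phi_z$ and $\psi_z$ the degree
$\deg z$, and $\psi^z$ the degree $-\deg z$. All creation operators of
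$\F^{\neu}\otimes\F^\sharp$ then have positive degree. So we obtain an
exhaustive filtration of $C(X,\F^\sharp)$ which is zero in negative degrees.
The cubic term of $d$ has degree $-\frac12$, so that
\[
\gr d=\sum_{z\in B}(-1)^{p(z)}a_z\psi^z,\qquad a_z=\bar z+\Phi_z .
\]
The $\bar z$ and the $\Phi_z$ define an action on $\gr X\otimes\F^{\neu}$ of
the Heisenberg superalgebra of the space $L(\g\oplus\g_{1/2})$. The radical
of its form is $L\g^f$. The span $I$ of the $a_z$ is isotropic and meets the
radical trivially. By \eqref{eq:dim},
$\dim\g+\dim\g_{1/2}=\dim\g^f+2\dim\n$. Hence there is a graded decomposition
\[
L(\g\oplus\g_{1/2})=L\g^f\oplus I\oplus I',
\]
with $I'$ isotropic and dual to $I$. There is no element of degree zero, and
our module is non-negatively graded. The Stone-von Neumann theorem gives
\[
\gr X\otimes\F^{\neu}=X'\otimes\mathrm{Fock}(I\oplus I'),
\]
where $X'$ is the joint kernel of the elements of negative degree in
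$I\oplus I'$. The radical $L\g^f$ acts on the factor $X'$.

The complex $\mathrm{Fock}(I\oplus I')\otimes\F^\sharp$ is a tensor product
of polynomial de Rham complexes, one for each $z\in B\cap\m$, and of Koszul
complexes, one for each remaining $z\in B$. Its cohomology is spanned by the
vacuum. Since the filtration is exhaustive and bounded below, we obtain (1)
and
\[
\gr H^0_\sharp(X)=X'.
\]

{\em Step 3: the symbols of the generators.}
We claim that $W^{(u)}(n)$ has filtration degree at most $\deg u(n)$, with
symbol $\overline{u(n)}$. The ghost terms of $J^{(v)}(m)$ have degree
$\deg v(m)-\frac12$, so the corresponding claim holds for $J^{(v)}(m)$. A
mode of weight $\mu$ of $J^{(v)}$, $v\in\g_{-s}$, thus has degree at most
$\frac12+s-c\mu$. A neutral mode of weight $\mu$ has degree $-c\mu$.

Let $u\in\g_{-j}$, and consider a product occurring in $W^{(u)}-J^{(u)}$. Let
its factors of type $J$ come from $\g_{-s_1},\dots,\g_{-s_r}$. By Theorem
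\ref{Th:KW}, $\sum(1+s_i)\le1+j$ and $s_i<j$. Hence
$\sum(\frac12+s_i)<\frac12+j$, which proves the claim.

{\em Step 4: conclusion.}
Use the filtration \eqref{eq:can}. The $W^{(u)}(n)$ with $u(n)\in\m$ strictly
lower it. Hence $F_0H^0_\sharp(X)=X^\m$ consists of singular vectors, and
every non-zero submodule contains a non-zero singular vector. The symbol of a
singular vector lies in $X'$ and is killed by $L\g^f\cap\m$. So it is killed
by all elements of negative degree in $L(\g\oplus\g_{1/2})$. By Step 1 it has
degree zero. This proves (2).

Exactness and faithfulness follow from (1) and (2). In particular $X$ is
irreducible if $H^0_\sharp(X)$ is. Conversely, let $X$ be irreducible. Any
non-zero weight vector $v\in X^\m$ generates $X$, so its weight is the
highest one. Thus $X^\m$ has only one weight. For such a $v$, apply Steps 2
and 3 to the compatible filtration $F_pX=U_pv$. Now $X'$ is generated by $v$
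over $L\g^f$, so $H_\sharp^0(X)$ is generated by $v$ over $\W^k(\g,f)$.
Together with (2), this proves irreducibility.
\end{proof}

\subsection{}
Every $M\in\cat_k$ is $(\m\cap L_+\g)$-Whittaker. The elements $\tilde z$,
for $z$ in our basis of $\fk$, are weight vectors. So
$\Gamma_\fk^i(M)\in\mathcal X_k$ by Lemma \ref{Lem:loc}.

\begin{Th}\label{Th:compare}
For $M\in\cat_k$ there are natural isomorphisms of $\W^k(\g,f)$-modules
\[
H^i(M)\cong H^0_\sharp(\Gamma_\fk^{b+i}(M)),
\]
which shift weights by a constant. In particular
$H^0(M)\cong H^0_\sharp(T_\fk M)$.
\end{Th}
\begin{proof}
Let $z\in\fk$. Up to sign, $[d,\psi_z]$ is the sum of $\tilde z$ and the
action of $z$ on $\F^\sharp$. The latter kills the vacuum, because
$L\n\cap\m$ is a subalgebra containing $z$. It is therefore locally
nilpotent. Hence $H_\sharp^\bullet(N)=0$ whenever $\tilde z$ is bijective on
$N$. It follows that $\Gamma_\fk(M)\to M$ induces an isomorphism on
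$H^\bullet_\sharp$. By Proposition \ref{Pro:Sk} (1),
\begin{equation}\label{eq:sharp}
H^i_\sharp(M)\cong H^0_\sharp(\Gamma_\fk^i(M)).
\end{equation}
It remains to prove that $H^i(M)\cong H^{b+i}_\sharp(M)$.

Take the resolution \eqref{eq:Koszul}, and let $C(P_\bullet,\F)$ be the total
complex formed with direct sums. We claim that $C(P_\bullet,\F)\to C(M,\F)$
is a quasi-isomorphism for $\F=\F^\sharp$ and for $\F=\F_{S_0}$.

For $\F^\sharp$, the cone of $C(P_{\le p},\F^\sharp)\to C(M,\F^\sharp)$ is
quasi-isomorphic to $C(Z,\F^\sharp)[p+1]$ for some $Z\in\cat_k$. By
\eqref{eq:sharp} it has no cohomology in degrees $\ge b-p$. Let $p$ tend to
infinity.

For $\F_{S_0}$, extend $\D$ to the Fock spaces. If $z=u(n)$, we give a
creation operator $\Phi_z$ or $\psi_z$ the eigenvalue $n$, and a creation
operator $\psi^z$ the eigenvalue $-n$. These eigenvalues are $\le0$, and $d$
does not lower $\D$. The subcomplex on which $\operatorname{Re}\D\ge-N$ is an
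exact functor of the module, and it vanishes on $P_p$ for large $p$. So our
map is a quasi-isomorphism on these subcomplexes, hence on their union. This
proves the claim.

Now pass from $S_0$ to $B\cap\m$ by adding one element $z\in L_-\n$ at a
time. If $z$ is even, then $\F_S\cong\F_{S\cup\{z\}}$, with the cohomological
degree raised by one. There are $b$ such steps. If $z$ is odd, then
$\gamma=\psi^z$ is even, and we use a change of picture (cf.\ \cite{FMS}).
There is an exact sequence
\[
0\to\F_{S\cup\{z\}}\to\F'\to\F_S[1]\to0,\qquad
\F'=\F_{S\cup\{z\}}[\gamma\inv].
\]
Its connecting map gives the required degree-preserving isomorphism, provided
that each $C(P_p,\F')$ is acyclic.

To see this, filter $C^i(P_p,\F')$ by the PBW degree in $U(L_-\g)$ minus $i$.
The filtration is exhaustive and bounded below for each $i$. The module
$\gr P_p$ is free over $S(L_-\g)$, and the graded differential is
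$\sum_{w\in B\setminus S_0}\pm w\psi^w$. It has the contracting homotopy
$\pm\gamma\inv\partial/\partial z$.
\end{proof}

\section{Vanishing and simplicity}
\subsection{}
The following theorem is proved in Section \ref{Sec:comp}.

\begin{Th}\label{Th:key}
\begin{enumerate}
\item $H^i(\m',M)=0$ for $i<b$ and $M\in\KL_k$.
\item $H^b(\m',V^k(\g)^*)$ has at most one weight.
\end{enumerate}
\end{Th}

\subsection{Main results}
\begin{Th}\label{Th:vanishing}
For every $k\in\C$ and $M\in\KL_k$ we have $H^i(M)=0$ for $i\ne0$. In
particular $H^0$ is exact on $\KL_k$.
\end{Th}
\begin{proof}
The complex $\Gamma_\fk(M)$ lives in degrees $0,\dots,b$. By Theorem
\ref{Th:key} (1) and Lemma \ref{Lem:loc} (3), its cohomology lies in degree
$b$. Apply Theorem \ref{Th:compare}.
\end{proof}

\begin{Th}\label{Th:simple}
For every $k\in\C$, the vertex algebra $H^0(L_k(\g))$ is zero or is the
simple graded quotient of $\W^k(\g,f)$.
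\end{Th}
\begin{proof}
Write $V=V^k(\g)$. By Theorem \ref{Th:compare} and Proposition \ref{Pro:Sk},
the space of singular vectors of $H^0(V^*)$ is $(T_\fk V^*)^\m$. By Lemma
\ref{Lem:loc} (3) and Theorem \ref{Th:key} (1),
\[
(T_\fk V^*)^\m\subset(T_\fk V^*)^{\m'}=H^b(\m',V^*).
\]
So, by Theorem \ref{Th:key} (2), all singular vectors of $H^0(V^*)$ have the
same weight.

Apply the exact functor $H^0$ to
$V\twoheadrightarrow L_k(\g)\hookrightarrow V^*$. We see that $H^0(L_k(\g))$
is a graded quotient of $\W^k(\g,f)$ and a submodule of $H^0(V^*)$. Suppose
that it is non-zero. Its vacuum is then a non-zero singular vector. Hence
every singular vector has weight zero and is a multiple of the vacuum. By
Proposition \ref{Pro:Sk} (2), every non-zero submodule of $H^0(L_k(\g))$
contains the vacuum, and so is the whole space.
\end{proof}

\section{Irreducibility of other modules}
By Theorem \ref{Th:compare} and Proposition \ref{Pro:Sk}, for $M\in\cat_k$
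the module $H^0(M)$ is zero (resp.\ irreducible) if and only if $T_\fk M$ is.
In this section we study $T_\fk M$.

\subsection{}
Let $A\subset L_-\g^{\ev}$ be an abelian positive subalgebra. Let $R$ be a
connected linear algebraic group acting on $\bg$ by automorphisms that
preserve $A$. We assume that the orbit of $\chi$ in $A^*$ is open, and denote
its stabilizer by $R_\chi$. A $\bg$-module is called {\em $R$-equivariant} if
it has a compatible rational action of $R$ in which $\Lie R$ acts by
operators from $\bg+\C\,\mathrm{id}$.

\begin{Lem}\label{Lem:abelian}
Let $N$ be $R$-equivariant. Then $\Gamma^i_A(N)=0$ for $i\ne\dim A$. If $N$
is irreducible, then:
\begin{enumerate}
\item $T_AN\ne0$ if and only if $N$ is torsion-free over $S(A)$;
\item $T_AN$ is a finite direct sum of irreducible modules, and is zero or
irreducible if $R_\chi$ is connected.
\end{enumerate}
\end{Lem}
\begin{proof}
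View $N$ as an $R$-equivariant quasi-coherent sheaf on $A^*$. Then
$\Gamma_A(N)$ computes its local cohomology at the point $\chi$. On the open
orbit $N$ is a homogeneous vector bundle, possibly of infinite rank, and so
is flat. This gives the vanishing. It also gives
\[
T_AN=\Delta\otimes_{S(A)}N,\qquad (T_AN)^A\cong N_\chi,
\]
where $\Delta$ is the top local cohomology of $S(A)$ and $N_\chi$ is the
fibre. The elements of $\bg$ act on the sheaf by differential operators, and
\eqref{eq:Ore} is the induced action on local cohomology. Hence $R_\chi$ acts
compatibly on $T_AN$, and its identity component preserves every submodule.

(1) We have $N_\chi=0$ if and only if $N$ is a torsion $S(A)$-module. The
torsion vectors form a $\bg$-submodule, since $\ad p$ is locally nilpotent on
$U(\bg)$ for each $p\in S(A)$.

(2) Let $X\ne0$ be an $R_\chi$-stable submodule of $T_AN$. Then $X^A$ is a
non-zero $R_\chi$-stable subspace of $N_\chi$, and defines a homogeneous
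subbundle over the open orbit. Let $N'\subset N$ consist of the vectors that
restrict to sections of this subbundle. It is an $R$-stable $S(A)$-submodule
whose restriction to the orbit is the subbundle.

Filter $\Delta\otimes_{S(A)}N'$ by the order of the pole. The graded space is
$S(A^*)\otimes X^A$, and $\Lie R$ acts on it by multiplication by the tangent
vectors to the orbit, which span $A^*$. Hence $\Delta\otimes_{S(A)}N'$ is
generated by $X^A$ under $\Lie R$, and so lies in $X$. By Lemma
\ref{Lem:gen}, $X=T_AN$.

This settles the case of connected $R_\chi$. In general, if $T_AN\neq0$, it
is the sum of the finitely many conjugates of a non-zero cyclic submodule. So
it has a maximal submodule. The intersection of the finitely many conjugates
of the latter is zero, which proves (2).
\end{proof}

\subsection{}\label{ss:O}
Put $\fb_0=\fb\cap\g_0^{\ev}$. In this subsection we consider the condition
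\begin{equation}\label{eq:short}
\g_j^{\ev}=0\ \text{ for }j>1,\qquad [\fb_0,f]=\g_{-1}^{\ev}.
\end{equation}
If the first equality holds, then the second holds for a generic choice of
$\fb$, since $\g_{-1}^{\ev}$ is a spherical $\g_0^{\ev}$-module \cite{Pa}.
Let $R\subset\Aut\bg$ be the connected group with Lie algebra
$\ad(\fb_0\oplus\C\D)$, and let $R_\chi$ be the stabilizer of $\chi|_\fu$.

\begin{Th}\label{Th:O}
Assume \eqref{eq:short}. Then $H^i(M)=0$ for $i\neq0$ and $M\in\BGG_k$. The
module $H^0(L(\lam))$ is a finite direct sum of irreducible modules. It is
non-zero if and only if $U(\fu)$ acts freely on the highest weight vector. In
that case it is irreducible if $R_\chi$ is connected.
\end{Th}
\begin{proof}
By \eqref{eq:short}, $\fk=\fu=\g_1^{\ev}t\inv$ is abelian and the $R$-orbit
of $\chi$ is open. An object of $\BGG_k$ is a direct sum of modules whose
$\bh$-weights lie in one coset of the root lattice. Each of these is
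$R$-equivariant, after the action of $\fb_0\oplus\C\D$ is shifted by a
character. Apply Lemma \ref{Lem:abelian}, Theorem \ref{Th:compare} and
Proposition \ref{Pro:Sk}.
\end{proof}

\begin{Rem}
For a minimal gradation, \eqref{eq:short} holds and $\fu=\C e_\theta(-1)$.
The group $R$ is the semidirect product of $R_\chi$ and the loop rotations,
so $R_\chi$ is connected. Thus $H^0(L(\lam))$ is zero if
$\langle\lam,\alpha_0\che\rangle\in\Z_{\ge0}$, and is irreducible otherwise,
as proved in \cite{A1}.
\end{Rem}

\begin{Rem}\label{Rem:sharp}
Let $\g$ be a Lie algebra with highest root $\theta$, and suppose that
$\theta(x)>1$. Then $H^0$ is not exact on $\BGG_k$. Indeed, a Verma module
$M(\mu)$ is free over $U(\fk)$ on a space on which $\DW$ is bounded above. So
$T_\fk M(\mu)$ is non-zero and $\DW$ is bounded above on it. As a graded
space it depends on $\mu$ only through a shift by $\mu(\DW)$. If
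$\langle\lam,\alpha_0\che\rangle=0$, then $M(\lam-\alpha_0)\subset M(\lam)$,
while $-\alpha_0(\DW)=\theta(x)-1>0$. Hence
$T_\fk M(\lam-\alpha_0)\to T_\fk M(\lam)$ is not injective.
\end{Rem}

\subsection{}
We now let the grading vary. For a nilpotent $f\in\g^{\ev}$, let $\cP(f)$ be
the convex set of grading elements $\eta$ such that $[\eta,f(1)]=-f(1)$ and
all eigenvalues of $\eta$ on $(\g^f)^{\ev}t\inv$ are $<\frac12$. Let
$\fk_\eta$ be the sum of the eigenspaces of $\eta$ in $L_-\g^{\ev}$ with
eigenvalue $>\frac12$. Write $T_{f,\eta}$ for the functor $T_{\fk_\eta}$
formed with the character attached to $f$. Note that $\eta_0\in\cP(f)$ and
$\fk_{\eta_0}=\fk$.

\begin{Pro}\label{Pro:exchange}
Let $M\in\KL_k$. If $T_{f,\eta}M$ is zero (resp.\ irreducible) for one
$\eta\in\cP(f)$, then it is so for all of them.
\end{Pro}
\begin{proof}
We show that both properties are locally constant in $\eta$. Fix $\eta$. Let
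$\q$ be the sum of its eigenspaces in $L\g^{\ev}$ with eigenvalue
$>\frac12$, and let $\fe_\pm$ be its $\frac12$-eigenspace in
$L_\pm\g^{\ev}$. For $\eta'$ near $\eta$ we have
$\fk_{\eta'}=\fk_\eta\oplus\fc$ with $\fc\subset\fe_-$. So it suffices to
compare $N=T_{\fk_\eta\oplus\fc}M$ with $T_zN$, for any subspace
$\fc\subset\fe_-$ and any $z\in\fe_-\setminus\fc$.

The functional $\chi$ is supported on the $1$-eigenspace of $\eta$, so
$\tilde z=z$. Since $\fe_-\cap L\g^f=0$, there is $\pi\in\fe_+$ with
$\omega(\pi,\fc)=0$ and $\omega(\pi,z)=1$. Put $\q'=\q\oplus\fc$. Then
$\q'\oplus\C\pi$ is positive. Its intersection with $L_+\g$ acts locally
nilpotently on $M$, since $L_+\g$ acts locally finitely. By Lemma
\ref{Lem:loc}, $N$ is $(\q'\oplus\C\pi)$-Whittaker.

Let $N'$ be any subquotient of $N$. Both $z$ and $\pi$ normalize $\q'$ and
preserve its character. So they act on $H^i(\q',N')$, with $[\pi,z]=1$ and
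with $\pi$ locally nilpotent. Therefore
\begin{equation}\label{eq:free}
H^i(\q',N')=\C[z]\otimes\ker\pi .
\end{equation}
The $z$-torsion of $N'$ is a submodule which, by \eqref{eq:free}, has no
$\q'$-invariants. So it is zero. The connecting map
$(T_zN')^{\q'}\to H^1(\q',N')$ vanishes, since its source is $z$-torsion and
its target is free. Thus
\begin{equation}\label{eq:inv}
(T_zN')^{\q'}=(\C[z^{\pm1}]/\C[z])\otimes (N')^{\q'\oplus\C\pi}.
\end{equation}
Hence $T_z$ is exact and faithful on the subquotients of $N$. So $T_zN=0$ if
and only if $N=0$, and $N$ is irreducible if $T_zN$ is.

Conversely, let $N$ be irreducible and let $X\subset T_zN$ be a non-zero
submodule. Then $X^{\q'}$ is non-zero and stable under $z$ and $\pi$. By
\eqref{eq:inv} it contains all the $z^{-n}v$ for some $v\ne0$. Lemma
\ref{Lem:gen} gives $X=T_zN$.
\end{proof}

\subsection{}
\begin{Th}\label{Th:typeA}
Let $\g=\mathfrak{sl}(m|n)$ with $m>n\ge0$. For every $f$, every good
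grading, every $k\in\C$ and every irreducible $L\in\KL_k$, the module
$H^0(L)$ is zero or irreducible.
\end{Th}
\begin{proof}
Choose a Jordan basis of $\C^{m|n}$ for $f$ made of $x$-eigenvectors of pure
parity, and take $\h$ diagonal. We regard any diagonal matrix as an element
of $\h$, modulo scalars. We prove, by induction on the rank of $f$, that
$T_{f,\eta}L$ is zero or irreducible for all $\eta\in\cP(f)$. By Proposition
\ref{Pro:exchange} it is enough to treat one $\eta$. For $f=0$ take
$\eta=\D$, for which $\fk_\eta=0$.

Let $f\neq0$. Let $v$ be the generator of a Jordan block of size $>1$, and
put $q=fv$. Let $f'$ kill $v$ and agree with $f$ on the other basis vectors.
Denote matrix units by $E_{ww'}$, and put $z=E_{vq}(-1)$ and $P=E_{vv}$. Note
that $P$ commutes with $f'$.

Define a diagonal matrix $y$ with $[y,f]=-f$ as follows. Put $y(v)=1$, and
give the generators of the other blocks of $f$ distinct values in $(0,1)$.
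Then $y(q)=0$. An endomorphism commuting with a nilpotent matrix is
determined by its values on the generators of the blocks. Hence the
eigenvalues of $\ad y$ on $\g^f$ are $<1$. The same holds on $\g^{f'}$,
except for the eigenvalue $1$ on the line $\C E_{vq}$.

For large $c$ put
\[
\eta=y+c(\D+y),\qquad \eta'=\eta-\tfrac34P .
\]
The eigenvalue of $\eta$ on $E_{ww'}(-r)$, $r\ge1$, is $j+c(j-r)$, where
$j=y(w)-y(w')$. It has absolute value $>2$ unless $j=r$. If $j=r$, then it
equals $r$, the vectors $w,w'$ lie in the same block of $f$, and $w'\neq v$.
Since $\eta'(z)=\frac14$, it follows that
\[
\eta\in\cP(f),\qquad \eta'\in\cP(f'),\qquad \fk_\eta=\fk_{\eta'}\oplus\C z .
\]
The subalgebra $\fk_{\eta'}$ is an ideal of $\fk_\eta$, and the characters
attached to $f$ and $f'$ agree on it. Therefore
\[
T_{f,\eta}L=T_zN,\qquad N=T_{f',\eta'}L .
\]
By induction $N$ is zero or irreducible. The operator $P$ is semisimple on
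$L$, with eigenvalues in one coset of $\Z$. The same is true on $N$, because
the elements inverted are eigenvectors of $\ad P$ with integral eigenvalues.
Thus $N$ is equivariant for the group $R=\C^\times$ generated by $\ad P$. We
have $[P,z]=z$ and $\chi(z)\neq0$, so Lemma \ref{Lem:abelian} applies to
$A=\C z$ with trivial stabilizer. Hence $T_zN$ is zero or irreducible.
\end{proof}

\section{The computation of $H^\bullet(\m',M^*)$}\label{Sec:comp}
In this section we prove Theorem \ref{Th:key}.

\subsection{}\label{ss:Wh}
Put $\fl=(\bg_0)^{\ev}$. The map $u\mapsto u(-j)-(x|u)K$, $u\in\g_j^{\ev}$,
identifies $\fl$ with the direct sum of the reductive Lie algebra
$\bigoplus_{j\in\Z}\g_j^{\ev}$ and the central subalgebra
$\C K\oplus\C\DW$. Under this identification $\fu$ is the positive part of an
integral good grading, and $\chi$ is the corresponding character. By
Skryabin's theorem, an $\fl$-module $Z$ on which the $\tilde z$, $z\in\fu$,
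are locally nilpotent satisfies
\begin{equation}\label{eq:Sk}
H^i(\fu,Z)=0\quad\text{for }i>0;
\end{equation}
see \cite{Sk}, \cite[Section 6]{GG} and, for good gradings,
\cite[Theorem 36 and its proof]{W}.

Put $\Wh(Y)=H_0(\fu,Y)$. Let $\mathcal Y$ be the category of
$\bh$-semisimple $\fl$-modules on which $\D$ has finite-dimensional
eigenspaces and eigenvalues in finitely many sets $s-\Z_{\ge0}$. Part (1) of
the next lemma goes back to Kostant and Lynch \cite{Ly}; we recall the
standard argument.

\begin{Lem}\label{Lem:Wh}
Let $Y\in\mathcal Y$.
\begin{enumerate}
\item $H_i(\fu,Y)\cong H^{\dim\fu-i}(\fu,Y)$ vanishes for $i\ne0$.
\item Whether $\Wh(Y)$ is zero depends only on the $\bh$-character of $Y$.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) The isomorphism is Poincar\'e duality. We may assume that $Y$ is finitely
generated over $\fl$. Then it is finitely generated over $U(\fu)$, since
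$\fl=\fu\oplus(\fl\cap\fp)$ and $\fl\cap\fp$ acts locally finitely. Put
$J(Y)=\bigcup_n(Y/I_\fu^nY)^*$. By the Artin-Rees property of $U(\fu)$
\cite{Mc}, $J$ is exact on finitely generated $U(\fu)$-modules. It sends
$U(\fu)$ to the module of polynomial functions on $\exp\fu$, which has no
higher cohomology. A free resolution of $Y$ therefore gives
$H_i(\fu,Y)^*=H^i(\fu,J(Y))$, where the right side is twisted by $-\chi$. Now
$J(Y)$ is an $\fl$-module, and \eqref{eq:Sk} applies to it.

(2) By (1), $\Wh$ is exact on $\mathcal Y$. The module $Y$ is the union of
its finitely generated submodules. These lie in the category $\BGG$ of $\fl$
and so have finite length. Hence $\Wh(Y)=0$ if and only if $\Wh$ kills every
irreducible subquotient of $Y$. The set of these subquotients is determined
by the character.
\end{proof}

\subsection{}
Put $\m^-=\bg_{<0}\oplus\fu$. It contains the same subalgebra $\fu$ as
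$\m'$, and $\chi$ is a character of it.

\begin{Pro}\label{Pro:dual}
For $M\in\KL_k$ and $q\in\Z$, the spaces $H^{q+\dim\fu}(\m',M^*)$ and
$H_q(\m^-,M)$ have the same set of weights.
\end{Pro}
\begin{proof}
The $\fl$-modules $M\otimes\Lambda^q(\bg_{<0})$ and
$M^*\otimes\Lambda^q((\bg_{>0})^*)$ belong to $\mathcal Y$. The Chevalley
anti-automorphism exchanges $\bg_{<0}$ and $\bg_{>0}$, and identifies the
second complex with the graded dual of the first. Hence
\[
Y_q=H_q(\bg_{<0},M)\quad\text{and}\quad Y^q=H^q(\bg_{>0},M^*)
\]
are objects of $\mathcal Y$ with the same character. By Lemma \ref{Lem:Wh}
(1), the Hochschild-Serre spectral sequences for the ideals $\bg_{<0}$ and
$\bg_{>0}$ give
\[
H_q(\m^-,M)=\Wh(Y_q),\qquad H^{q+\dim\fu}(\m',M^*)=\Wh(Y^q).
\]
The element $\DW$ is central in $\fl$. Apply Lemma \ref{Lem:Wh} (2) to each
of its eigenspaces.
\end{proof}

\subsection{}
\begin{Pro}\label{Pro:Weyl}
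We have $H_q(\m^-,V(E))=0$ for $q<a$. There is a constant $\mu_0$ such that
each weight of $H_a(\m^-,V(E))$ is the sum of $\mu_0$ and a weight of $E$.
\end{Pro}
\begin{proof}
We have $\m^-=\fr\oplus\fs$, with the subalgebras
\[
\fr=\m^-\cap L_-\g,\qquad
\fs=\m^-\cap L_+\g=\bigoplus_{0\le n<j}\g_{-j}t^n .
\]
Since $L_-\g=\fr\oplus\fa\oplus\fv^{\od}$, the module $V(E)$ is free over
$U(\fr)$. So is its tensor product with $\Lambda^q(\m^-/\fr)$. By the
Hochschild-Serre spectral sequence for the subalgebra $\fr$, the homology
$H_\bullet(\m^-,V(E))$ is computed by the complex
\[
K_q=H_0\bigl(\fr,V(E)\otimes\Lambda^q(\m^-/\fr)\bigr)
\cong S(\fa\oplus\fv^{\od})\otimes E\otimes\Lambda^q(\fs).
\]
Here we use ordered monomials. The weights of $\fa$ are positive, and
$S(\fv^{\od})$ and $\Lambda^q(\fs)$ are finite-dimensional. So each $K_q$ has
finite-dimensional weight spaces.

Filter $K_\bullet$ as follows. Give $u(n)$, $u\in\g_j$, the degree
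$\frac12-j$ in both the symmetric and the exterior algebra. Give a vector of
$E$ with $x$-eigenvalue $j$ the degree $-j$. To compute the differential one
reorders monomials by \eqref{eq:comm}, lets $L_+\g$ act on $E$, moves the
factors $\tilde z$, $z\in\fr$, to $\Lambda^\bullet(\m^-/\fr)$, and takes
brackets in $\fs$. The term $\omega$ of \eqref{eq:comm} preserves the degree.
The other two terms of \eqref{eq:comm}, and the other three operations, lower
it. Hence $\gr K_\bullet$ is the Koszul complex of $\fs$, regarded as an
abelian superalgebra, acting on $S(\fa\oplus\fv^{\od})$ by the derivations
$\omega(s,\cdot)$ and trivially on $E$.

We have $\omega(\fs,\fv^{\od})=0$ for reasons of weight. The space $\fa$ is
the sum of the $\g_it^{-n}$ with $1\le n<i$. Such a summand is paired by
$\omega$ with $\g_{1-i}t^{n-1}$, which lies in $\fs$. Since $\ad f$ is
injective on $\g_i$, the map $\fs\to\fa^*$ is surjective. Let $\fs_0$ be its
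kernel. Then
\[
H_\bullet(\gr K)\cong H_\bullet(\fa^*,S(\fa))\otimes\Lambda^\bullet(\fs_0)
\otimes S(\fv^{\od})\otimes E .
\]
For an even variable $y$, the operator $\partial_y$ on $\C[y]$ is surjective
with one-dimensional kernel. This gives one-dimensional homology in degree
one. For an odd variable, $\C[y]$ is free of rank one over $\C[\partial_y]$.
This gives one-dimensional homology in degree zero. So
$H_\bullet(\fa^*,S(\fa))$ is a line placed in degree $a$. Let $\mu_0$ be its
weight. The space $S(\fv^{\od})$ has weight zero, and the filtration is
finite on each weight space of $K_q$. Both assertions follow.
\end{proof}

\subsection{}
Let $M\in\KL_k$. By Proposition \ref{Pro:Weyl}, the terms of the resolution
\eqref{eq:Koszul} satisfy $H_q(\m^-,P_p)=0$ for $q<a$. Hence $H_q(\m^-,M)=0$
for $q<a$. By Proposition \ref{Pro:dual}, $H^i(\m',M^*)=0$ for $i<b$. Every
object of $\KL_k$ is of the form $M^*$, so Theorem \ref{Th:key} (1) follows.
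Part (2) follows from Proposition \ref{Pro:Weyl} with $E=\C$, together with
Proposition \ref{Pro:dual}.\qed

\appendix
\section{Two reducible reductions}
In both examples $\g$ is a Lie algebra, and $f$ is subregular with its Dynkin
grading. The operator $\DW$ will have a highest eigenvalue on
$T_\fk L(\lam)$; let $Z$ be the corresponding eigenspace. If $T_\fk L(\lam)$
is irreducible, then $Z$ is irreducible over $\fl=\bg_0$, by the PBW theorem.
So, by Theorem \ref{Th:compare} and Proposition \ref{Pro:Sk}, it suffices to
show that $Z$ is non-zero and reducible.

\subsection{A module in $\KL_k$}
\begin{Pro}
Let $\g=\mathfrak{sp}_4$, with $\alpha_1$ short, and let
$\lam=-2\Lambda_0+\Lambda_1$. Then $L(\lam)\in\KL_{-1}$, and $H^0(L(\lam))$
is non-zero and reducible.
\end{Pro}
\begin{proof}
Here $\fk=\fu$, and $[\fl,\fl]\cong\mathfrak{sp}_4$ has simple roots
$\alpha_0,\alpha_1$. The highest $\DW$-eigenspace $Y$ of $L(\lam)$ is the
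irreducible $\fl$-module of highest weight $\lam$. Consider the oscillator
representation of the dual pair $(O_2,\mathfrak{sp}_4)$ on polynomials in two
vectors $v_1,v_2\in\C^2$. Its subspace of $SO_2$-weight $1$ is irreducible
and is generated by linear functions \cite{KV}. Comparing highest weights, we
identify it with $Y$. The algebra $\fu$ acts by multiplication by the inner
products $(v_i,v_j)$.

The character $\chi$ is a non-degenerate Gram matrix. Its fibre is a copy of
$O_2$, and $T_\fu Y$ is the part of $SO_2$-weight $1$ of the local cohomology
along this fibre. The two components of the fibre are free $SO_2$-orbits.
They split $Z=T_\fu Y$ into two non-zero summands.
\end{proof}

\subsection{An admissible module}
Let $\g=G_2$, with $\alpha_1$ long and $\alpha_2$ short. Then
$\alpha_1(x)=1$, $\alpha_2(x)=0$ and
$K=\alpha_0\che+2\alpha_1\che+\alpha_2\che$. Choose $\lam$ with
\[
\langle\lam+\rho,\alpha_0\che\rangle=\tfrac12,\qquad
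\langle\lam+\rho,\alpha_1\che\rangle=
\langle\lam+\rho,\alpha_2\che\rangle=\tfrac14 .
\]
These numbers are positive and rational, so $\lam$ is admissible. Its level
is $-\frac{11}4$.

\begin{Pro}
For every subregular $f\in\g_{-1}$, the module $H^0(L(\lam))$ is non-zero and
reducible.
\end{Pro}
\begin{proof}
We have $\fk=\C z\oplus\fu$ with $z=e_\theta(-1)$. Over the
$\mathfrak{sl}_2$ attached to $\alpha_0$, the module $L(\lam)$ is a direct
sum of Verma modules with non-integral highest weights. Each of them is sent
by $T_z$ to an irreducible lowest weight module. So a non-zero submodule of
$T_zL(\lam)$ contains all the $z^{-n}v$ for some $v\ne0$. By Lemma
\ref{Lem:gen}, $T_zL(\lam)$ is irreducible. The vector $z\inv v_\lam$ is a
highest weight vector for the Borel subalgebra reflected in $\alpha_0$, which
contains $\bg_{>0}$.

The algebra $[\fl,\fl]\cong G_2$ has simple roots
$\beta_1=\alpha_0+\alpha_1$ and $\beta_2=\alpha_2$. The highest
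$\DW$-eigenspace $Y$ of $T_zL(\lam)$ is thus the irreducible $\fl$-module
whose $\rho$-shifted highest weight takes the values $\frac34$ and $\frac14$
on $\beta_1\che$ and $\beta_2\che$. The only integral positive coroot is
$\beta_1\che+\beta_2\che=(\beta_1+3\beta_2)\che$, with value $1$. Hence the
annihilator $I$ of $Y$ is a maximal ideal of $U(\fl)$, and $Y$ is the
quotient of a Verma module $U(\fl)v$ by the submodule generated by one
singular vector $v'$. Let $F_1,F_2$ be the negative simple root vectors. By
\cite{MFF}, $v'=F_2^{11/4}F_1F_2^{1/4}v$, so that
\[
F_2^nv'=\sum_{i=0}^3\binom{n+11/4}{i}(\ad F_2)^i(F_1)\,F_2^{n+3-i}v .
\]
Put $\chi_i=\chi((\ad F_2)^iF_1)$. Then $\Wh(Y)$ is the quotient of
$\C[F_2]$ by the span of the polynomials
\[
\sum_{i=0}^3\binom{n+11/4}{i}\chi_iF_2^{n+3-i},\qquad n\ge0.
\]
Up to non-zero factors, the $\chi_i$ are the coefficients of the binary cubic
$f\in\g_{-1}$, which has distinct roots. If $\chi_0\ne0$, then
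$\dim\Wh(Y)=3$. If $\chi_0=0$, then $\chi_1\ne0$ and $\dim\Wh(Y)=2$. Both
cases occur, and the corresponding characters are conjugate under the Levi
subgroup normalizing $\fu$.

Put $Z=T_\fu Y$. By \eqref{eq:Sk} and the proof of Lemma \ref{Lem:loc} (1),
$Z^\fu=H^{\dim\fu}(\fu,Y)\cong\Wh(Y)$. By \eqref{eq:Ore}, $I$ kills $Z$.
Skryabin's equivalence identifies $Z$ with the module $Z^\fu$ over the finite
$\W$-algebra. Since $I$ is maximal, all its composition factors correspond to
the primitive ideal $I$.

By a theorem of Losev \cite[Section 1.2]{Lo}, the finite-dimensional
irreducible modules corresponding to one primitive ideal are conjugate under
the component group of the centralizer of the nilpotent element. So they have
a common dimension, which is unchanged when $\chi$ is conjugated. This
dimension divides both $2$ and $3$, and hence equals $1$. Therefore $Z$ has
length $2$ or $3$.
\end{proof}

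\end{document}
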